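\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\rd}{{\rm d}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bE}{{\bf E}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cN}{{\cal N}}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\tri}{|\!|\!|}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Var}{\operatorname{Var}}

\title{Quantum diffusion of the random Schr\"odinger evolution\\ without diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation on $\bR^d$, $d\ge3$, with a Poisson random
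potential of strength $\lambda$, on the scales $t\sim\lambda^{-2-\kappa}$ and
$x\sim\lambda^{-2-\kappa/2}$. Erd\H os, Salmhofer and Yau proved that for small
$\kappa$ and every $L^2$ initial state the averaged Wigner distribution tends to
a solution of a heat equation as $\lambda\to0$. We give a short, self-contained
proof, valid for $0<\kappa<1/11$ in every dimension $d\ge 3$. It uses no
perturbation series. A majorant principle and the Poincar\'e inequality show that
the Green function near one obstacle is almost the free one. One integration by
parts and Plancherel's identity then give the Boltzmann equation, at fixed times,
throughout the diffusive time interval.
\end{abstract}

\noindent{\bf AMS Subject Classification:} 82C44, 82C10, 81Q10, 60G55

\section{Introduction}

A quantum particle among many weak, randomly placed obstacles evolves unitarily,
and yet on large scales its density spreads like heat. Erd\H os, Salmhofer and
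Yau \cite{ESYI,ESYII} proved this for times that exceed the mean free time by a
negative power of the coupling constant. Their proof classifies and estimates
Feynman diagrams of unbounded order. We prove their theorem by comparing the
system with itself after the addition of a single obstacle.

The wave function is $\psi_t=e^{-itH}\psi_0\in L^2(\bR^d)$, where
\begin{equation}\label{H}
 H=H_0+\lambda V,\qquad H_0=-\tfrac12\Delta,\qquad
 V(x)=\sum_\gamma v_\gamma B(x-y_\gamma).
\end{equation}
The profile $B$ is a real, radial Schwartz function with
$0\in\operatorname{supp}\wh B$, where
$\wh f(p)=(2\pi)^{-d/2}\int e^{-ip\cdot x}f(x)\rd x$. The positions and charges
$(y_\gamma,v_\gamma)$ form a Poisson process on $\bR^d\times\bR$ with intensity
$\rd y\,M(\rd v)$. Here $M$ is a finite measure with
\begin{equation}\label{mom}
 \int v^2M(\rd v)=1,\qquad \int v^{2d}M(\rd v)<\infty .
\end{equation}
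If $M$ is a probability measure, the obstacles have unit density and i.i.d.\
charges of law $M$. Self-adjointness of $H$ is checked in Appendix~\ref{app:poisson}.

The Wigner distribution and its rescaled version are
$$
 W_\psi(x,p)=\int e^{ip\cdot y}\,\ov{\psi(x+\tfrac y2)}\,\psi(x-\tfrac y2)
 \frac{\rd y}{(2\pi)^{d}},\qquad
 W^\e_\psi(X,p)=\e^{-d}W_\psi(X/\e,p),
$$
and the macroscopic variables $T,X$ are defined by
\begin{equation}\label{scale}
 t=\lambda^{-2-\kappa}T,\qquad x=X/\e,\qquad \e=\lambda^{2+\kappa/2}.
\end{equation}
Put $e(p)=p^2/2$. The Boltzmann collision operator
\begin{equation}\label{L}
 La(p)=2\pi\int|\wh B(p-q)|^2\,\delta(e(p)-e(q))\,[a(q)-a(p)]\,\rd q
\end{equation}
generates a jump process $p(\tau)$ on each sphere $\{e(p)=e\}$, $e>0$. If
${\cal E}_e$ denotes its expectation with uniformly distributed $p(0)$, the
diffusion constant is
$$
 D_e=\frac1d\int_0^\infty{\cal E}_e[\,p(\tau)\cdot p(0)]\,\rd\tau .
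$$
It is finite and positive (Appendix~\ref{app:gen}). We write $Pa(p)$ for the
average of $a$ over the sphere of radius $|p|$, and we set $F_0=|\wh\psi_0|^2$.

\begin{theorem}\label{main}
Let $d\ge3$ and $0<\kappa<1/11$. Let $\psi_0\in L^2(\bR^d)$ have norm one, and let
$\cO$ be a Schwartz function on $\bR^d\times\bR^d$. Let $f$ solve
$$
 \partial_Tf(T,X,e)=D_e\Delta_Xf(T,X,e),\qquad f(0,X,e(p))=\delta(X)\,PF_0(p).
$$
Then, under the scaling \eqref{scale},
\begin{equation}\label{limit}
 \iint\cO\;\bE W^\e_{\psi_t}\,\rd X\rd p
 =\iint\cO(X,p)f(T,X,e(p))\,\rd X\rd p+I(\lambda^{-\kappa}T)+o(1)
\end{equation}
as $\lambda\to0$, uniformly in $T\in[0,T_0]$ for any fixed $T_0$. The initial layer
$$
 I(\tau)=\int F_0\;e^{\tau L}(1-P)\cO(0,\cdot)\,\rd p
$$
tends to zero as $\tau\to\infty$, and it vanishes identically if $F_0$ or
$\cO(0,\cdot)$ is radial. In particular, $\bE W^\e_{\psi_t}$ converges weakly to
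$f(T,X,e(p))$ for every $T>0$, uniformly on compact subsets of $(0,\infty)$.
\end{theorem}

This is Theorem 1.1 of \cite{ESYII}, where the range for $d=3$ is $\kappa<1/500$
and the first, third and fifth moments of the charges are assumed to vanish. The
formulations differ in three further points. First, the Fourier transform in
\cite{ESYII} has $2\pi$ in the exponent. The substitution $x\to2\pi x$, with a
rescaling of $B$ and $M$, converts that convention into ours and accounts for
the factor $(2\pi)^{-2}$ in the diffusion constant there. Second, the integral
over the energy shell in the initial condition must be normalized, as it is in
$PF_0$, for the limit to have mass one. Third, uniformity on $[0,T_0]$ is stated in
\cite{ESYII} without the term $I$. This cannot hold literally for general data,
because at $T=0$ the left side of \eqref{limit} tends to $\int F_0\,\cO(0,\cdot)$
and not to $\int PF_0\,\cO(0,\cdot)$. Formula \eqref{limit} is the form of the
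statement that is uniform on the closed interval.

\bigskip

On the kinetic scale $\kappa=0$, the Boltzmann equation was derived by Spohn
\cite{Sp} for short times and by Erd\H os and Yau \cite{EY} for all times. After
\cite{ESYI,ESYII}, Hern\'andez \cite{H} found a second derivation of diffusion in
the continuum, which includes $d=2$. It combines wave packets, diagrams and an
approximate semigroup property. Bruned and Clarisse \cite{BC} have recently recast
the integration algorithm of \cite{ESYI} in graph theoretic terms. For the lattice
model, Gao \cite{G} has proposed a proof of diffusion at fixed disorder near the
band edge, based on inputs that he describes as awaiting verification. That
preprint also refers to recent fixed-time weak coupling results for the Anderson
model, which we have not been able to consult.

The work closest to ours is that of Black, Drogin and Hern\'andez \cite{BDH}; see
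also the notes \cite{Hnotes}. Without using diagrams, they prove time-averaged
diffusive bounds for the lattice model with Gaussian disorder. Their bounds hold
with high probability and for larger $\kappa$ than ours, but they do not give a
scaling limit of the evolution. We take three ideas from \cite{BDH}. The
Poincar\'e inequality bounds the fluctuation of the Green function by an $L^4$
norm. This norm should be estimated at $\im z\approx\lambda^2$ and then
transferred to smaller $\im z$. The expected Green function is then found from a
self-consistent equation.

The two other main components of \cite{BDH} are not needed here. One is the theory
of $\ell^p\to\ell^q$ bounds for the random resolvent, which rests on the Dyson
series estimates of \cite{BDHtail} and on restriction-type estimates for the free
resolvent. We replace it by Lemma~\ref{lem:major}, a version for ergodic operators
of the Hardy--Littlewood majorant property for even exponents \cite{HL}. It is
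proved by the tensor product argument familiar from Schur's product theorem. The
other is the $T$-equation \cite{EKYY} for products of two resolvents, with its
error analysis and its inversion. We replace it by the argument of
Section~\ref{sec:boltz}, which needs only a local estimate on one resolvent and
works directly at fixed time. These two replacements are the contribution of this
paper.

The remaining devices are classical. Induction on $\im z$ and the notation $\prec$
come from local laws for random matrices \cite{BK}. Passing from resolvents to time
integrals by Plancherel's identity goes back to Kato \cite{K}. Section
\ref{sec:mainterm} is the usual second order computation of a weak coupling
generator \cite{D}, and Section~\ref{sec:heat} uses the correctors of transport
theory \cite{BLP}. We quote only textbook results; the probabilistic ones are
stated in Appendix~\ref{app:poisson}.

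\section{Preliminaries}

\subsection{Notations}

The scalar product $(\cdot,\cdot)$ of $L^2(\bR^d)$ is linear in its second
argument, $\|\cdot\|$ is the $L^2$ norm or the operator norm, and
$\la x\ra=(1+x^2)^{1/2}$. A function of $p$ also stands for the corresponding
Fourier multiplier. Constants $C$ never depend on $\lambda$, which is always
small. We put $t_0=\lambda^{-2-\kappa}T_0$. For $\xi\in\bR^d$ and a bounded
function $a$, let
$$
 \Op_\xi(a)=e^{i\xi\cdot x}a(p+\xi/2).
$$
Then
\begin{equation}\label{op}
 \|\Op_\xi(a)\|=\|a\|_\infty,\quad \Op_\xi(a)^*=\Op_{-\xi}(\bar a),\quad
 [H_0,\Op_\xi(a)]=\Op_\xi(\xi\cdot p\,a).
\end{equation}
If we write $\cO(X,p)=\int e^{ik\cdot X}\cO_k(p)\rd k$, then
\begin{equation}\label{wig}
 \iint\cO\,W_\psi^\e\,\rd X\rd p=\int\big(\psi,\Op_{\e k}(\cO_k)\psi\big)\rd k,
 \qquad \int\|\cO_k\|_\infty\rd k<\infty .
\end{equation}
Hence each of the three terms in \eqref{limit} is Lipschitz in $\psi_0$ on the unit
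sphere of $L^2$, uniformly in $\lambda$ and $T$. We may therefore assume from now on that
$$
 \wh\psi_0\in C_c^\infty(\bR^d\setminus\{0\}).
$$

For a random variable $Y$ and a deterministic $\Phi>0$ we write $Y\prec\Phi$ if
$$
 (\bE|Y|^r)^{1/r}\le C_{r,\delta}\,\lambda^{-\delta}\Phi
 \qquad\mbox{for all } r<\infty,\ \delta>0 .
$$
The constants are uniform in positions, momenta, charges, energies and times. We use
the same notation when $Y$ is deterministic. Such bounds can be multiplied, and
they can be integrated against deterministic weights. H\"older's inequality in the form
$\bE|Y|Z\le(\bE|Y|^r)^{1/r}(\sup Z)^{1/r}(\bE Z)^{1-1/r}$ gives one more rule:
\begin{equation}\label{rule}
 Y\prec\Phi,\quad 0\le Z\le\lambda^{-C},\quad \bE Z\prec\Psi,\quad \Psi\ge\lambda^C
 \quad\Longrightarrow\quad \bE|Y|Z\prec\Phi\Psi .
\end{equation}

\subsection{The truncation}

We remove large charges and large momenta. Put $\theta=\lambda^{2/5}$. Let $\omega$
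be the counting measure of the obstacles with $\lambda|v_\gamma|\le\theta$. Its
intensity is
$$
 \rd\nu={\bf 1}(\lambda|v|\le\theta)\,\rd w\,M(\rd v).
$$
Since $M$ has a finite sixth moment,
\begin{equation}\label{m}
 m:=\int_{\lambda|v|\le\theta}v^2M(\rd v)=1-O(\lambda^{12/5}).
\end{equation}
Fix a smooth radial function $0\le\Pi_1\le1$ that equals $1$ for $|p|\le1$ and $0$
for $|p|\ge2$, and let $\Pi(p)=\Pi_1(p/\zeta)$. With $B_w=B(\cdot-w)$, define
$$
 V'=\int vB_w\,\rd(\omega-\nu),\qquad H'=H_0+\lambda\Pi V'\Pi .
$$

\begin{lemma}\label{lem:trunc}
We have $\lambda V'(x)\prec\theta$. Moreover, one can choose
$\zeta=\zeta(\lambda)\to\infty$ with $\zeta\prec1$ so that, with $c=\lambda\bE V(0)$,
\begin{equation}\label{trunc}
 \bE\sup_{0\le t\le t_0}\big\|e^{-it(H-c)}\psi_0-e^{-itH'}\psi_0\big\|\to0 .
\end{equation}
\end{lemma}

{\it Proof.} Write $V-\bE V=V_1+V_2+V_3$ with independent centered terms, where
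$V_1+V_2=V'$ and $V_1$ is the part of $V'$ with $|w|\le\lambda^{-5}$. For $j\ge2$, the
$j$-th cumulant of $\lambda\partial^\beta V_1(x)$ is at most
$C\theta^j\int_{|w|\le\lambda^{-5}}|\partial^\beta B(x-w)|\rd w$ in absolute value.
The $j$-th moment therefore obeys the same bound. Without the restriction on $w$
this gives $\lambda V'(x)\prec\theta$. With the restriction it gives, for each $n\ge1$
and each even $r$,
$$
 \bE\|\lambda V_1\|_{W^{2n+1,r}}^r\le C_{n,r}\,\theta^r\lambda^{-5d}.
$$
Take $r$ large. By Sobolev's inequality, the event
$\Omega=\{\|\lambda V_1\|_{C^{2n}}\le1\}$ has probability tending to one.

We compare both evolutions with $\psi^1_s=e^{-isH_1}\psi_0$, where
$H_1=H_0+\lambda V_1$. On $\Omega$, the conserved norm $\|(H_1+2)^n\psi^1_s\|$ is
equivalent to the $H^{2n}$ norm, with deterministic constants. Thus
$\|\psi_s^1\|_{H^{2n}}\le C_n$. Since $i[H_1,x]=p$, it follows that
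$$
 \|\la x\ra\psi_s^1\|\le C\la s\ra,\qquad
 \lambda\|(V_1-\Pi V_1\Pi)\psi^1_s\|\le C_n\zeta^{-2n}.
$$
In particular $\psi_s^1$ lies in the domains of $H$ and $H'$ (Appendix~\ref{app:poisson}).
The potentials $V_2,V_3$ are independent of $\psi^1_s$ and of $\Omega$, and
$$
 \bE V_2(x)^2\le\int_{|w|>\lambda^{-5}}B(x-w)^2\rd w\le C\lambda^{10}\la x\ra^2,
 \qquad \bE V_3(x)^2\le C\lambda^{12/5}.
$$
Also $\|\la x\ra\Pi g\|\le C\|\la x\ra g\|$ uniformly in $\zeta\ge1$. By Duhamel's
formula, the left side of \eqref{trunc} is at most
$$
 2\bP(\Omega^c)+C_nt_0\big(\zeta^{-2n}+\lambda^6t_0+\lambda^{11/5}\big).
$$
For $\zeta=\lambda^{-2/n}$ and fixed $n$ this tends to zero, because $\kappa<1/5$.
Now let $n=n(\lambda)$ tend to infinity sufficiently slowly. $\;\Box$

\medskip

By \eqref{wig} and \eqref{trunc}, it suffices to prove \eqref{limit} for $H'$.
{\it From now on $H$, $V$ and $\psi_t$ denote the truncated objects, and all charges
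satisfy $\lambda|v|\le\theta$.} The law of $H$ is still invariant under
translations and rotations.

\subsection{Kernels and stationarity}

Let $\phi_x$ be the real Schwartz function for which $(\Pi g)(x)=(\phi_x,g)$. Then
$\|\phi_x\|\prec1$ and $\|\phi_x\|_{L^1}\le C$. For a bounded operator $Y$ we write
$$
 Y(x,y)=(\phi_x,Y\phi_y),
$$
which is the integral kernel of $\Pi Y\Pi$. To localize near a point $w$ we use
$$
 h_w(x)=\la x-w\ra^{-d},\qquad b_w=h_w\Pi,\qquad
 \wt B_w:=\Pi B_w\Pi=b_w^*\beta_wb_w .
$$
Here $\beta_w=B_w/h_w^2$ is a bounded function. Clearly
\begin{equation}\label{b}
 \int\|b_wg\|^2\rd w\le C\|g\|^2,\qquad
 \|b_wYb_w^*\|^2\le\iint h_w(x)^2h_w(y)^2|Y(x,y)|^2\rd x\rd y .
\end{equation}

A random field or operator is called {\it stationary} if translating the obstacles
translates it in the same way. For a stationary $Z(x,y)\ge0$ we have
$\bE Z(w,0)=\bE Z(0,-w)$, and hence the mass transport identity
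\begin{equation}\label{mt}
 \bE\int Z(w,0)\rd w=\bE\int Z(0,x)\rd x .
\end{equation}
Similarly, let $Z(w)\ge0$ be a stationary field and $Y$ a bounded stationary operator.
Translation by $w$ and Plancherel's identity give
\begin{align}
 \bE\int Z(w)|(\phi_{w+x},Y\psi_0)|^2\rd w
 &=\bE\, Z(0)\int|(Y^*\phi_x,\psi_0(\cdot+w))|^2\rd w\nonumber\\
 &\le(2\pi)^d\|\wh\psi_0\|_\infty^2\;\bE\, Z(0)\|Y^*\phi_x\|^2 . \label{spread}
\end{align}

For a function $F$ of the configuration, $F^+$ denotes its value after an obstacle
$(w,v)$ has been added, and $DF=F^+-F$. The dependence on $(w,v)$ is suppressed.
For $z=\alpha+i\eta$ with $\eta>0$ we put
$$
 G=(H-z)^{-1},\qquad G_0=(H_0-z)^{-1},\qquad \bar G=\bE G .
$$
As $H$ commutes with complex conjugation, $G^*\phi_x$ is the complex conjugate of
$G\phi_x$, and $G(x,y)=G(y,x)$. The resolvent identity gives
\begin{equation}\label{res}
 DG=-\lambda v\,G^+\wt B_wG=-\lambda v\,G\wt B_wG^+
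\end{equation}
and the Ward identity
\begin{equation}\label{ward}
 \int|G(x,y)|^2\rd x\le\|G\phi_y\|^2=\eta^{-1}\im G(y,y).
\end{equation}

\subsection{Structure of the proof}

The proof consists of three theorems, each of which is used to prove the next.

\begin{theorem}[The Green function is locally free]\label{thm:local}
Let $\eta=\lambda^{2+\kappa}$ and $K=\lambda^{-\kappa}$. Uniformly in $\alpha\in\bR$,
$$
 \|G\phi_x\|^2\prec K/\eta,\qquad
 \bE\|b_w(G^+-G_0)b_w^*\|^2\prec\la v\ra^2\lambda^2K^8 .
$$
\end{theorem}

In the other two theorems we fix $k\in\bR^d$ and set
$$
 \xi=\e k,\qquad \mu_t(a)=\bE\big(\psi_t,\Op_\xi(a)\psi_t\big),\qquad
 \mbox{so that}\quad|\mu_t(a)|\le\|a\|_\infty .
$$

\begin{theorem}[The Boltzmann equation holds up to time $t_0$]\label{thm:boltz}
Let $t\le t_0$. Let $a_s$, $0\le s\le t$, be continuously differentiable in $s$, with
$a_s$ and $\partial_sa_s$ in a fixed bounded subset of
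$C_c^\infty(\bR^d\setminus\{0\})$. Then, uniformly in $t$ and in the family $a_s$,
$$
 \mu_t(a_t)-\mu_0(a_0)-\int_0^t\mu_s\big((\partial_s+i\xi\cdot p+\lambda^2L)a_s\big)\rd s
 \prec\lambda^{(1-11\kappa)/2}.
$$
\end{theorem}

\begin{theorem}[Diffusive limit of a Fourier mode]\label{thm:heat}
If $a$ is continuous and vanishes at infinity, then, uniformly in $T\in[0,T_0]$,
\begin{equation}\label{mode}
 \mu_t(a)=\int F_0\Big[e^{-TD_{e(p)}k^2}Pa+e^{\lambda^2tL}(1-P)a\Big]\rd p+o(1).
\end{equation}
\end{theorem}

{\it Proof of Theorem \ref{main}.} Apply \eqref{mode} to $a=\cO_k$ and integrate over
$k$, using \eqref{wig}. The error is at most $4\|\cO_k\|_\infty$, so dominated
convergence applies to its supremum over $T$. Since
$$
 \int e^{ik\cdot X}f(T,X,e(p))\rd X=e^{-TD_{e(p)}k^2}PF_0(p),\qquad
 \int\cO_k\,\rd k=\cO(0,\cdot),
$$
we obtain \eqref{limit}. The properties of $I$ are shown in Appendix~\ref{app:gen}. $\;\Box$

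\medskip

Here is the mechanism. Integration by parts expresses $\partial_t\mu_t$ through the
wave scattered by one additional obstacle. Because the potential enters through a
commutator, this wave is needed only near that obstacle. If it propagated freely, we
would obtain the collision operator $L$. The other obstacles matter only when they
send the wave back to where it started, and all such returns together are measured by
$b_w(G^+-G_0)b_w^*$. There are about $\lambda^2t\sim\lambda^{-\kappa}$ collisions, so
any bound on this operator by a fixed power of $\lambda$ suffices for small $\kappa$.

The variance of $G(x,y)$ is essentially at most $\lambda^2\bE\int|G(x,0)|^4\rd x$. For
$G_0$ this integral is harmless when $d\ge3$. For $G$ it can be bounded by induction as
long as $\eta\gg\lambda^2$. The majorant principle then passes to
$\eta=\lambda^{2+\kappa}$ at the cost of a factor $\lambda^{-4\kappa}$, which the
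prefactor $\lambda^2$ absorbs.

\section{The majorant principle}

For a stationary operator $Y$ and $r\ge2$ define the seminorm
$$
 \tri Y\tri_r=\Big(\bE\int|Y(x,0)|^r\rd x\Big)^{1/r}.
$$
The function $Y(\cdot,0)=\Pi Y\phi_0$ has $L^2$ norm at most $\|Y\|\|\phi_0\|$ and
supremum at most $\|Y\|\|\phi_0\|^2$. Hence
\begin{equation}\label{triv}
 \|Y(\cdot,0)\|_{L^r}\le C\zeta^d\|Y\|.
\end{equation}

\begin{lemma}[Majorant principle]\label{lem:major}
If $r$ is even and $g_1,g_2$ are bounded Borel functions with $|g_1|\le g_2$, then
$\tri g_1(H)\tri_r\le\tri g_2(H)\tri_r$.
\end{lemma}

{\it Proof.} Let $r=2j$ and let $\Lambda$ be a cube. Define
$J:L^2(\Lambda)\to L^2(\bR^d)^{\otimes j}$ by
$Ju=\int_\Lambda u(x)\phi_x^{\otimes j}\rd x$. The kernel of $J^*Y^{\otimes j}J$ is
$Y(x,y)^j$. Put $S=(g_2(H)^{1/2})^{\otimes j}J$ and $U=((g_1/g_2)(H))^{\otimes j}$, with
$0/0=0$. Then $\|U\|\le1$, so the Schwarz inequality for the trace gives
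\begin{align*}
 \iint_{\Lambda^2}|g_1(H)(x,y)|^r&=\|S^*US\|_{\rm HS}^2
 =\operatorname{tr}(U^*SS^*\,USS^*)\\
 &\le\|SS^*\|_{\rm HS}^2=\|S^*S\|_{\rm HS}^2=\iint_{\Lambda^2}|g_2(H)(x,y)|^r .
\end{align*}
The expectations of the integrands depend only on $x-y$. Take expectations, divide by
$|\Lambda|$, and let $\Lambda\uparrow\bR^d$. $\;\Box$

\begin{lemma}[Change of scale]\label{lem:scale}
Let $r$ be even and $\lambda^3\le\eta\le\eta'\le1$. If
$\tri\im G(\alpha+i\eta')\tri_r\prec1$ uniformly in $\alpha$, then
$\tri G(\alpha+i\eta)\tri_r\prec\eta'/\eta$ uniformly in $\alpha$.
\end{lemma}

{\it Proof.} For all real $s$,
$$
 \frac1{|s-i\eta|}\le1+\frac{3\eta'}\eta\int_{-2}^2\im\frac1{s-u-i\eta'}\;
 \frac{\rd u}{|u|+\eta'} .
$$
This is clear for $|s|\ge1$. For $|s|\le1$, the interval $|u-s|\le\eta'$ contributes at
least $(|s|+2\eta')^{-1}$ to the integral, and $|s|+2\eta'\le3(\eta'/\eta)|s-i\eta|$.
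Now put $s=H-\alpha$ and use Lemma~\ref{lem:major}, the triangle inequality and
\eqref{triv}. The $u$-integral costs a factor $O(|\log\lambda|)\prec1$. $\;\Box$

\section{Proof of Theorem \ref{thm:local}}

In the first two subsections we assume that, uniformly in $\alpha$,
\begin{equation}\label{hyp}
 \tri G\tri_r\prec K\ \mbox{ for all even } r\ge4,\qquad
 \eta\le1,\qquad\max\{1,\lambda^2/\eta\}\le K\le\lambda^{-1/5}.
\end{equation}
The Fourier transform of $G(\cdot,y)$ is supported in $|p|\le2\zeta$, so Bernstein's
inequality gives $\|G(\cdot,y)\|_\infty\le C\zeta^{d/r}\|G(\cdot,y)\|_{L^r}$. Together
with \eqref{b} and \eqref{ward}, this shows that
\begin{equation}\label{entry}
 G(x,y)\prec K,\qquad\|b_wGb_w^*\|\prec K,\qquad\|G\phi_x\|^2\prec K/\eta .
\end{equation}

\subsection{Fluctuations}

\begin{lemma}\label{lem:fluct}
Under \eqref{hyp},
\begin{equation}\label{fl1}
 \bE\|b_w(G^+-\bar G)b_w^*\|^2\prec\la v\ra^2\lambda^2K^4 .
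\end{equation}
If in addition $\lambda^2K^3\le\eta$, then $\tri G-\bar G\tri_r\prec1$ for all even $r\ge4$.
\end{lemma}

{\it Proof. Step 1: the effect of one obstacle.} By \eqref{res},
$$
 DG=-\lambda v\,Gb_w^*\,\Theta\,b_wG,\qquad
 \Theta=\beta_w-\lambda v\,\beta_w\,b_wG^+b_w^*\,\beta_w .
$$
We always have $\|\Theta\|\le C/\eta$. Call $w$ {\it bad} if
$\theta\|\beta_w\|_\infty\|b_wGb_w^*\|>1/2$. Since $\theta K\le\lambda^{1/5}$,
\eqref{entry} shows that this has probability $O(\lambda^N)$ for every $N$. If $w$ is
not bad, then \eqref{res} gives $\|b_wG^+b_w^*\|\le2\|b_wGb_w^*\|$, and so
$\|\Theta\|\le C$. Hence
$$
 \|\Theta\|\le\Gamma_w:=C\big(1+\eta^{-1}{\bf 1}(w\mbox{ is bad})\big)\prec1 .
$$
In terms of the stationary field $Q(w,x)=\Gamma_w\|b_wG\phi_x\|^2$ we obtain
\begin{equation}\label{DG}
 |DG(x,y)|^2\le\lambda^2v^2Q(w,x)Q(w,y),\qquad
 \|b_w(DG)b_w^*\|\prec\lambda\la v\ra K^2 .
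\end{equation}

{\it Step 2: integrals of $Q$.} Put $S_j(w)=\int Q(w,x)^j\rd x$ and
$S'=\int Q(w,0)\rd w$. We claim that
\begin{equation}\label{S}
 S_1(w)\prec K/\eta,\qquad \bE S_j(w)\prec K^{2j}\quad(j\ge2),\qquad S'\prec K/\eta .
\end{equation}
By Jensen's inequality and the symmetry of $G$,
$$
 S_j(w)\le C\,\Gamma_w^j\int h_w(y)^2\int|G(x,y)|^{2j}\rd x\,\rd y .
$$
The first bound now follows from \eqref{ward} and \eqref{entry}, and the second from
\eqref{hyp} and \eqref{rule}. Here and below, the deterministic bounds $\lambda^{-C}$
required in \eqref{rule} come from $\|G\|\le1/\eta$, \eqref{b} and \eqref{triv}. Next,
$$
 S'\le C\|G\phi_0\|^2+C\eta^{-1}\int{\bf 1}(w\mbox{ is bad})\|b_wG\phi_0\|^2\rd w .
$$
The last term is at most $\lambda^{-C}$. By \eqref{mt}, its expectation is at most
$\lambda^{-C}\bP(0\mbox{ is bad})$. All its moments are thus $O(\lambda^N)$, which
proves \eqref{S}.

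{\it Step 3: concentration.} The Poincar\'e inequality \eqref{poinc}, the Schwarz
inequality and \eqref{mt} give
$$
 \Var G(x,y)\le\lambda^2\,\bE\int Q(w,x)Q(w,y)\rd w\le\lambda^2\,\bE S_2(0)\prec\lambda^2K^4 .
$$
With \eqref{b} and \eqref{DG} this proves \eqref{fl1}.

For $r=2j\ge4$ we apply the moment inequality \eqref{poincr} to $G(x,0)$ and integrate
over $x$. Since $(\lambda v)^{2j}\le\lambda^2v^2\theta^{2j-2}$,
\begin{align*}
 \tri G-\bar G\tri_r^r\le{}&C\lambda^{2j}\,\bE\int\Big(\int Q(w,0)Q(w,x)\rd w\Big)^j\rd x\\
 &+C\lambda^2\theta^{2j-2}\,\bE\int Q(w,0)^jS_j(w)\rd w .
\end{align*}
By H\"older's inequality, the first $x$-integral is at most $(S')^{j-1}Z$, where
$Z=\int Q(w,0)S_j(w)\rd w$. By \eqref{mt}, $\bE Z=\bE S_1(0)S_j(0)$. Again by
\eqref{mt}, the second expectation equals $\bE S_j(0)^2$, which is at most
$\bE S_1(0)S_{2j-1}(0)$. Thus \eqref{S} and \eqref{rule} yield
$$
 \tri G-\bar G\tri_r^r\prec\Big(\frac{\lambda^2K^3}\eta\Big)^j
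 +\frac{\lambda^2K^3}\eta\,(\theta K^2)^{2j-2}.
$$
This proves the last assertion, because $\theta K^2\le1$. $\;\Box$

\subsection{The expectation}

\begin{lemma}\label{lem:mean}
Under \eqref{hyp}, $\bar G(x,y)-G_0(x,y)\prec\lambda K^4$.
\end{lemma}

{\it Proof.} We may take $y=0$. For a Schwartz function $g$,
$$
 (g,\phi_0)=((H_0-\bar z)g,G\phi_0)+\lambda\int v\,(\wt B_wg,G\phi_0)\,\rd(\omega-\nu).
$$
By \eqref{ibp} and \eqref{res}, the last term has expectation
$-\lambda^2\int v^2\,\bE(g,\wt B_wG^+\wt B_wG\phi_0)\rd\nu$. Write
$G^+=\bar G+(G^+-\bar G)$. Then, in the sense of distributions,
\begin{equation}\label{sce}
 (H_0-z-\lambda^2\Sigma)\bar G\phi_0=\phi_0+\lambda^2R,\qquad
 \Sigma=m\int\wt B_w\bar G\wt B_w\,\rd w,
\end{equation}
where
$$
 |(g,R)|\le C\int v^2\,\|b_wg\|\;\bE\Big[\|b_w(G^+-\bar G)b_w^*\|\,\|b_wG\phi_0\|\Big]\rd\nu .
$$
Apply the Schwarz inequality to the expectation and then to the $w$-integral. By
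\eqref{fl1}, \eqref{b} and \eqref{entry}, we get $\|R\|\prec\lambda K^2(K/\eta)^{1/2}$.

The operator $\Sigma$ is the radial Fourier multiplier
$$
 \Sigma(p)=m\,\Pi(p)^2\int e^{-ip\cdot x}(B*B)(x)\,\bar G(x,0)\,\rd x .
$$
Thus $|\Sigma|+|\nabla\Sigma|\prec K$. Also $\im\Sigma\ge0$, because $\im\bar G\ge0$
as an operator. Let $\Sigma_0$ be the value of $\Sigma$ at the radius
$\rho=\sqrt{2\max\{\alpha,0\}}$. Put $z'=z+\lambda^2\Sigma_0$ and $G_1=(H_0-z')^{-1}$.
Then $\im z'\ge\eta$, and \eqref{sce} becomes
\begin{equation}\label{sce2}
 \bar G(x,0)-G_1(x,0)=\lambda^2\big(\phi_x,G_1(\Sigma-\Sigma_0)\bar G\phi_0\big)
 +\lambda^2(\phi_x,G_1R).
\end{equation}
We have
$$
 \big||p|-\rho\big|\le\frac{2|e(p)-\alpha|}{|p|},\qquad
 \frac{|e(p)-\alpha|}{|e(p)-z'|}\le1+\frac{\lambda^2|\Sigma_0|}\eta\prec K^2 .
$$
So the multiplier $G_1(\Sigma-\Sigma_0)$ is $\prec K^3/|p|$. Since $d\ge3$, we have
$\||p|^{-1}\phi_x\|\prec1$. The first term on the right of \eqref{sce2} is therefore
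$\prec\lambda^2K^3(K/\eta)^{1/2}\le\lambda K^4$.

By Lemma~\ref{lem:free}, $\|G_1^*\phi_x\|^2\prec1/\eta$. Hence the second term is
$\prec\lambda^3K^{5/2}/\eta\le\lambda K^{4}$. The same lemma gives
$G_1(x,0)-G_0(x,0)\prec\lambda K^{1/2}$. $\;\Box$

\subsection{Induction on scales}

Let $\eta_n=\lambda^{2-2(9/10)^n}$. We claim that for each fixed $n\ge0$,
\begin{equation}\label{ind}
 \tri\im G(\alpha+i\eta_n)\tri_r\prec1\qquad\mbox{for all even } r\ge4,
\end{equation}
uniformly in $\alpha$. Since $\eta_0=1$, the case $n=0$ follows from \eqref{triv}.

Assume \eqref{ind} for some $n$. Take $\eta=\eta_{n+1}$ and $K=\eta_n/\eta_{n+1}$. Then
$1\le K\le\lambda^{-1/5}$ and $\lambda^2K^9=\eta$. By Lemma~\ref{lem:scale}, the
hypothesis \eqref{hyp} holds, and Lemma~\ref{lem:fluct} gives
$\tri G-\bar G\tri_r\prec1$. The function $(\bar G-G_0)(\cdot,0)$ is bounded in
$L^\infty$ by Lemma~\ref{lem:mean}, and in $L^2$ by \eqref{entry} and
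Lemma~\ref{lem:free}. Hence
$$
 \tri\bar G-G_0\tri_r^r\prec(\lambda K^4)^{r-2}K/\eta\le\lambda^2K^9/\eta=1 .
$$
Finally, $\tri\im G_0\tri_r\prec1$ by Lemma~\ref{lem:free}, and
$(\im G)(x,y)=\im(G(x,y))$ by symmetry. This proves \eqref{ind} for $n+1$.

Now let $\eta=\lambda^{2+\kappa}$ and $K=\lambda^{-\kappa}$. Lemma~\ref{lem:scale} gives
$\tri G\tri_r\prec K\lambda^{-2(9/10)^n}$ for every $n$, which means that
$\tri G\tri_r\prec K$. So \eqref{hyp} holds, and Theorem~\ref{thm:local} follows from
\eqref{entry}, \eqref{fl1}, Lemma~\ref{lem:mean} and \eqref{b}. $\;\Box$

\section{Proof of Theorem \ref{thm:boltz}}\label{sec:boltz}

In this section $\eta=\lambda^{2+\kappa}$ and $K=\lambda^{-\kappa}=\lambda^2/\eta$. Thus
$t_0=T_0/\eta$ and $\lambda K^{11}\le1$. The error to be proved is $\lambda^{1/2}K^{11/2}$.

\subsection{Adding one obstacle}

Let $A=\Op_\xi(a_s)$ and $C_w=i[\wt B_w,A]$; we suppress their dependence on $s$. For
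small $\lambda$ we have $\Pi A=A\Pi=A$, so $C_w=i\Pi[B_w,A]\Pi$. The integral kernel of
$A$ is $O(\la x-y\ra^{-2d-1})$. By Schur's test, $h_wAh_w^{-1}$ and $h_w^{-1}Ah_w$ are
bounded. Hence so is $h_w^{-1}[B_w,A]h_w^{-1}$, and
\begin{equation}\label{C}
 |(g,C_wg')|\le C\|b_wg\|\,\|b_wg'\| .
\end{equation}

The field $Z(x)=\int|v|h_w(x)^2\rd(\omega+\nu)$ satisfies $|V|\le CZ$ and
$\bE Z(0)^2\le C$. Applying \eqref{spread} to $Z^2$ and $Y=e^{-isH}$, we find
\begin{equation}\label{Z}
 \bE\|Z\Pi\psi_s\|^2\prec1 .
\end{equation}
In particular, both terms of $H\psi_s=H_0\psi_s+\lambda\Pi V\Pi\psi_s$ lie in $L^2$
almost surely, and Duhamel's formula gives
\begin{equation}\label{short}
 \bE\|e^{-iuH_0}\psi_{s-u}-\psi_s\|\prec\min\{1,\lambda u\},\qquad0<u\le s .
\end{equation}
By \eqref{op},
$$
 \frac{\rd}{\rd s}(\psi_s,A\psi_s)
 =\big(\psi_s,\Op_\xi((\partial_s+i\xi\cdot p)a_s)\psi_s\big)
 +\lambda\int v\,(\psi_s,C_w\psi_s)\,\rd(\omega-\nu).
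$$
The bounds \eqref{C} and \eqref{Z} provide the integrability needed for \eqref{ibp}.
Therefore
\begin{equation}\label{exact}
 \mu_t(a_t)-\mu_0(a_0)-\int_0^t\mu_s((\partial_s+i\xi\cdot p)a_s)\rd s
 =\lambda\int_0^t\!\!\int v\,\bE D(\psi_s,C_w\psi_s)\,\rd\nu\,\rd s .
\end{equation}

We split the scattered wave $D\psi_s$ into a freely propagating part and a remainder:
$$
 D\psi_s=\lambda v\chi_s+R_s,\qquad
 \chi_s=-i\int_0^se^{-iuH_0}\wt B_w\psi_{s-u}\,\rd u .
$$
Here $\chi_s$ depends on $w$, and $R_s$ depends on $(w,v)$. Then
\begin{align}
 D(\psi_s,C_w\psi_s)={}&\lambda v\big[(\psi_s,C_w\chi_s)+(\chi_s,C_w\psi_s)\big]\label{split1}\\
 &+(\psi_s,C_wR_s)+(R_s,C_w\psi_s)+(D\psi_s,C_wD\psi_s).\label{split2}
\end{align}

\subsection{Error terms}

For a random family $g_s\in L^2$ that may depend on $w$, put
$$
 \cN(g)^2=\bE\int\rd w\int_0^{t_0}\|b_wg_s\|^2\rd s .
$$
By \eqref{b}, $\cN(\psi)^2\le C/\eta$. Let $g^\sharp(z)=i\int_0^\infty e^{izs}g_s\rd s$.
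Since $\eta t_0=T_0$, Plancherel's identity gives
\begin{equation}\label{planch}
 \cN(g)^2\le C\int_\bR\rd\alpha\;\bE\int\|b_wg^\sharp(\alpha+i\eta)\|^2\rd w .
\end{equation}

\begin{lemma}\label{lem:err}
We have $\cN(\chi)^2\prec1/\eta$ and $\cN(R)^2\prec\la v\ra^4\lambda^3K^9/\eta$.
\end{lemma}

{\it Proof.} We have $\psi^\sharp=G\psi_0$, and so by \eqref{res}
$$
 \chi^\sharp=-G_0\wt B_wG\psi_0,\qquad R^\sharp=-\lambda v\,(G^+-G_0)\wt B_wG\psi_0 .
$$
By Lemma~\ref{lem:free}, $\|b_wG_0b_w^*\|\prec1$. The first bound follows from
\eqref{planch}, \eqref{b} and the identity $\int\|G\psi_0\|^2\rd\alpha=\pi/\eta$.

For the second bound, fix $v$ and put $\Delta_w=\|b_w(G^+-G_0)b_w^*\|$. This field is
stationary and at most $2/\eta$. Multiply \eqref{spread} by $h_0(x)^2$ and integrate
over $x$. The result is
$$
 \bE\int\Delta_w^2\|b_wG\psi_0\|^2\rd w\le C\,\bE\,\Delta_0^2\int h_0(x)^2\|G\phi_x\|^2\rd x .
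$$
Since $\lambda V(x)\prec1$, we have $\|H\phi_x\|\prec1$. The identity
$zG\phi_x=GH\phi_x-\phi_x$ and Theorem~\ref{thm:local} thus give
$\|G\phi_x\|^2\prec\min\{K/\eta,(\eta\alpha)^{-2}\}$. Using \eqref{rule} and the bound on
$\bE\Delta_0^2$ from Theorem~\ref{thm:local}, we conclude that
$$
 \cN(R)^2\prec\la v\ra^4\lambda^4K^8\int_\bR\min\Big\{\frac K\eta,\frac1{\eta^2\alpha^2}\Big\}\rd\alpha .
$$
The integral equals $4K^{1/2}\eta^{-3/2}=4K/(\lambda\eta)$. $\;\Box$

\medskip

Since $\lambda K^9\le1$, the lemma also gives $\cN(D\psi)^2\prec\la v\ra^4\lambda^2/\eta$.
By \eqref{C} and \eqref{mom}, the contribution of \eqref{split2} to \eqref{exact} is at most
\begin{equation}\label{errtot}
 C\lambda\int_{\lambda|v|\le\theta}|v|\Big[\cN(\psi)\cN(R)+\cN(D\psi)^2\Big]M(\rd v)
 \prec\lambda^{1/2}K^{11/2}+\lambda K .
\end{equation}

\subsection{The main term}\label{sec:mainterm}

Fix $s$ and write $a=a_s$. By the definition of $\chi_s$,
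$$
 \int(\psi_s,C_w\chi_s)\rd w=\int_0^s\big(\psi_s,\cK_u\,e^{-iuH_0}\psi_{s-u}\big)\rd u,\quad
 \cK_u=\int[\wt B_w,A]e^{-iuH_0}\wt B_we^{iuH_0}\rd w .
$$
For a bounded multiplier $g$ we have $\int B_w\,g(p)B_w\,\rd w=(|\wh B|^2*g)(p)$. Since
$e^{i\xi\cdot x}$ commutes with $B_w$, it follows that $\cK_u=\Op_\xi(\sigma_u^\xi)$, where
$$
 \sigma_u^\xi(p)=\Pi(p_+)\Pi(p_-)\int|\wh B(p_--q)|^2\,\Pi(q)^2\,[a(q_+)-a(p)]\,
 e^{iu(e(p_-)-e(q))}\rd q
$$
and $p_\pm=p\pm\xi/2$, $q_+=q+\xi/2$. As functions of $q$, the amplitude and its
$\xi$-derivatives are bounded in $W^{d+1,1}$, uniformly in $p$ and $\xi$. Differentiating
the phase in $\xi$ gives a factor of at most $\zeta|u|$. So \eqref{disp} implies
$$
 |\sigma_u^\xi|\le C\la u\ra^{-3/2},\qquad|\nabla_\xi\sigma_u^\xi|\prec\la u\ra^{-1/2}.
$$
We now replace $e^{-iuH_0}\psi_{s-u}$ by $\psi_s$, using \eqref{short}, and
$\sigma_u^\xi$ by $\sigma_u^0$, using $|\xi|\le\lambda$. In expectation both errors are
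$$
 \prec\int_0^\infty\la u\ra^{-3/2}\min\{1,\lambda\la u\ra\}\rd u\le C\lambda^{1/2}.
$$
After extending the $u$-integral to infinity we obtain
\begin{equation}\label{half}
 \bE\int(\psi_s,C_w\chi_s)\rd w-\int_0^\infty\mu_s(\sigma_u^0)\rd u\prec\lambda^{1/2}+\la s\ra^{-1/2}.
\end{equation}

The other term in \eqref{split1} is the complex conjugate of $(\psi_s,C_w^*\chi_s)$, and
$C_w^*=i[\wt B_w,\Op_{-\xi}(\bar a)]$. It therefore satisfies \eqref{half} with
$\sigma_{-u}^0$ in place of $\sigma^0_u$. Fourier inversion in the energy gives
$$
 \int_\bR\sigma_u^0(p)\,\rd u=\Pi(p)^4La(p)=La(p),
$$
since $\Pi=1$ on the support of $La$. Hence the contribution of \eqref{split1} to
\eqref{exact} is $m\lambda^2\int_0^t\mu_s(La_s)\rd s$, up to an error
$\prec\lambda^2(t_0\lambda^{1/2}+t_0^{1/2})\le C\lambda^{1/2}K$. By \eqref{m}, replacing $m$
by $1$ causes a smaller error. Together with \eqref{errtot}, this proves
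Theorem~\ref{thm:boltz}. $\;\Box$

\section{Convergence to the heat equation}\label{sec:heat}

We prove Theorem~\ref{thm:heat}. Put $\delta=\lambda^{\kappa/2}$, so that
$i\xi\cdot p+\lambda^2L=\lambda^2(i\delta k\cdot p+L)$ and $\lambda^2\delta^2t=T$. The error
in Theorem~\ref{thm:boltz} is $o(1)$ because $\kappa<1/11$. Moreover,
$$
 \mu_0(a)=\int F_0\,a\,\rd p+O(|\xi|\,\|a\|_\infty).
$$
We first take $a=gY$, where $g\in C_c^\infty(\bR^d\setminus\{0\})$ is radial and $Y$ is a
homogeneous harmonic polynomial of degree $\ell$. By Lemma~\ref{lem:gen},
$La=-\gamma_\ell(|p|)a$.

\medskip

{\it Case $\ell\ge1$.} Here $Pa=0$, and $\gamma_\ell\ge c>0$ on the support of $g$. So
$a_s=e^{-\lambda^2(t-s)\gamma_\ell}a$ is admissible in Theorem~\ref{thm:boltz}, and
$(\partial_s+\lambda^2L)a_s=0$. The transport term contributes at most
$C|\xi|\int_0^te^{-c\lambda^2(t-s)}\rd s=O(\delta)$. Hence
$\mu_t(a)=\mu_0(e^{\lambda^2tL}a)+o(1)$, which is \eqref{mode}.

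\medskip

{\it Case $\ell=0$.} We may take $a=g$. The polynomial $Y_2=(k\cdot p)^2-k^2p^2/d$ is
harmonic. Define
$$
 \Phi=1+i\delta\,\frac{k\cdot p}{\gamma_1}-\delta^2\frac{Y_2}{\gamma_1\gamma_2}.
$$
By Lemma~\ref{lem:gen}, $D_{e(p)}=p^2/(d\gamma_1)$. So on the support of $g$,
$$
 (i\delta k\cdot p+L)\Phi=\delta^2\,\frac{Y_2-(k\cdot p)^2}{\gamma_1}+O(\delta^3)
 =-\delta^2D_{e(p)}k^2\,\Phi+O(\delta^3).
$$
Take $a_s=e^{-\lambda^2\delta^2(t-s)D_{e(p)}k^2}g\,\Phi$. Since $L$ commutes with radial
factors, $(\partial_s+i\xi\cdot p+\lambda^2L)a_s=O(\lambda^2\delta^3)$. Its integral over
$[0,t]$ is $O(\delta)$. As $\Phi=1+O(\delta)$, Theorem~\ref{thm:boltz} gives
$\mu_t(g)=\mu_0(e^{-TD_{e(p)}k^2}g)+o(1)$, which is \eqref{mode}.

\medskip

{\it General $a$.} The span of the functions $gY$ contains all products of such a $g$ with
a polynomial. By the Stone--Weierstrass theorem it is dense in
$C_0(\bR^d\setminus\{0\})$. Both $\mu_t(a)$ and the integral in \eqref{mode} are linear in
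$a$ and bounded by $3\|a\|_\infty$. Hence \eqref{mode} holds whenever $a(0)=0$.

To remove this condition, choose a radial $g\in C_c^\infty(\bR^d\setminus\{0\})$ with
$0\le g\le1$ and $g=1$ on the support of $F_0$. The case $\ell=0$, $k=0$ shows that
$$
 \bE\|(1-g(p))\psi_t\|^2\le1-\bE(\psi_t,g(p)\psi_t)=o(1).
$$
Since $\Op_\xi(a(1-g))=\Op_\xi(a)(1-g(p))+O(|\xi|)$ in norm, replacing $a$ by $ag$ changes
$\mu_t(a)$ by $o(1)$. It does not change the integral in \eqref{mode}. All errors in this
section are uniform in $T\in[0,T_0]$, and the proof is complete. $\;\Box$

\appendix

\section{Spectrum of the Boltzmann generator}\label{app:gen}

\begin{lemma}\label{lem:gen}
On the sphere $|p|=\rho>0$, the operator $L$ multiplies spherical harmonics of degree $\ell$
by $-\gamma_\ell(\rho)$. Here $\gamma_0=0$, and $\gamma_\ell$ is smooth and strictly positive
on $(0,\infty)$ for $\ell\ge1$. Moreover, $D_{e(p)}=p^2/(d\gamma_1(|p|))$.
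\end{lemma}

{\it Proof.} Let $P_\ell$ be the Gegenbauer polynomial of degree $\ell$ for $S^{d-1}$,
normalized by $P_\ell(1)=1$. The Funk--Hecke formula says that an integral operator on
$S^{d-1}$ with continuous kernel $\varphi(n\cdot n')$ multiplies harmonics of degree $\ell$ by
$\int\varphi(n\cdot n')P_\ell(n\cdot n')\rd n'$. Thus
$$
 \gamma_\ell(\rho)=2\pi\rho^{d-2}\int_{S^{d-1}}|\wh B(\rho(n-n'))|^2\,[1-P_\ell(n\cdot n')]\,\rd n'.
$$
For $\ell\ge1$ we have $P_\ell\le1$ on $[-1,1]$, with equality at only finitely many points.
Since $\wh B$ is radial and $0\in\operatorname{supp}\wh B$, it is nonzero on an open interval of
radii inside $(0,2\rho)$. Hence $\gamma_\ell>0$. Finally, $Lp=-\gamma_1p$ gives
${\cal E}_e[\,p(\tau)\cdot p(0)]=\rho^2e^{-\gamma_1\tau}$. $\;\Box$

\medskip

The semigroup $e^{\tau L}$ is a contraction in the supremum norm on each sphere, and the
spherical harmonics span a dense set of continuous functions there. So for continuous $a$ we
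have $e^{\tau L}(1-P)a\to0$ on each sphere, and $Pe^{\tau L}(1-P)a=0$. With dominated
convergence, this gives the properties of $I$ stated in Theorem~\ref{main}.

\section{Estimates on the free propagator}

The explicit kernel of $e^{-iuH_0}$ gives $\|e^{-iuH_0}\|_{L^1\to L^\infty}\le C|u|^{-d/2}$.
Since $\|\wh g\|_{L^1}\le C\|g\|_{W^{d+1,1}}$ and $d\ge3$, it follows that
\begin{equation}\label{disp}
 \Big|\int g(q)e^{-iue(q)}\rd q\Big|\le C\la u\ra^{-3/2}\|g\|_{W^{d+1,1}} .
\end{equation}

\begin{lemma}\label{lem:free}
Uniformly for $z,z'$ in the upper half plane, and for every $r\ge4$,
\begin{gather*}
 G_0(z)(x,y)\prec1,\qquad (G_0(z)-G_0(z'))(x,y)\prec|z-z'|^{1/2},\\
 \|G_0(z)\phi_x\|^2\prec1/\im z,\qquad\tri\im G_0(z)\tri_r\prec1 .
\end{gather*}
\end{lemma}

{\it Proof.} The bounds on $\|\phi_x\|$ and $\|\phi_x\|_{L^1}$ give
$(\phi_x,e^{-iuH_0}\phi_y)\prec\la u\ra^{-3/2}$. The first two estimates follow from
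$G_0(z)=i\int_0^\infty e^{izu}e^{-iuH_0}\rd u$ and
$|e^{izu}-e^{iz'u}|\le\min\{2,|z-z'|u\}$. The third follows from the first and the Ward
identity.

For the last one, let ${\cal J}(x)=\int_{S^{d-1}}e^{in\cdot x}\rd n$. The standard Bessel
function bound $|{\cal J}(x)|\le C\la x\ra^{-(d-1)/2}$ shows that ${\cal J}\in L^r$, because
$2(d-1)>d$. In polar coordinates,
$$
 (\im G_0)(x,0)=(2\pi)^{-d}\int_0^{2\zeta}\Pi(\rho)^2\,{\cal J}(\rho x)\,
 \im\frac1{\rho^2/2-z}\;\rho^{d-1}\rd\rho .
$$
Since $d-2-d/r>0$, Minkowski's inequality gives
$$
 \tri\im G_0\tri_r\le C\int_0^{2\zeta}\rho^{d-2-d/r}\,\im\frac1{\rho^2/2-z}\;\rho\,\rd\rho
 \le C\zeta^{d-2}.\qquad\Box
$$

\section{General facts on Poisson potentials}\label{app:poisson}

{\bf Self-adjointness.} By \eqref{mom}, the identically distributed variables
$Z_n=\sum_\gamma|v_\gamma|\la n-y_\gamma\ra^{-d-1}$, $n\in{\mathbb Z}^d$, have a finite moment
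of order $2d$. By the Borel--Cantelli lemma, $\sup_nZ_n/\la n\ra<\infty$ almost surely. Hence
the potential in \eqref{H}, each of its truncations, and their gradients are almost surely
$O(\la x\ra)$. This remains true after adding an obstacle.

Nelson's commutator theorem \cite[Theorem X.37]{RS} states the following. Let $N\ge1$ be
self-adjoint, and let $H$ be symmetric on a core of $N$. If on this core
$$
 \|Hg\|\le C\|Ng\|,\qquad|(Hg,Ng)-(Ng,Hg)|\le C(g,Ng),
$$
then $H$ is essentially self-adjoint there. Take $N=1+x^2-\Delta$ on the Schwartz space. The
operators $\Pi$ and $[\Pi,x_j]$ are convolutions with Schwartz functions. So for the original
and for the truncated Hamiltonian, $\|[H,x_j]g\|$ and $\|[H,p_j]g\|$ are bounded by a random
constant times $\|N^{1/2}g\|$, and both hypotheses hold. The domain of the closure contains
every $g\in H^2$ with $\la x\ra g\in L^2$.

\medskip

\noindent{\bf Integration by parts and concentration.} Let $\omega$ be a Poisson process with
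$\sigma$-finite intensity $\nu$, and let $D_uF(\omega)=F(\omega+\delta_u)-F(\omega)$. Mecke's
formula \cite[Theorem 4.1]{LP} states that
$\bE\int F(\omega,u)\,\omega(\rd u)=\int\bE F(\omega+\delta_u,u)\,\nu(\rd u)$ for $F\ge0$.
Consequently, if $\bE\int|F|\,\rd(\omega+\nu)<\infty$, then
\begin{equation}\label{ibp}
 \bE\int F(\omega,u)\,(\omega-\nu)(\rd u)=\int\bE\,D_uF(\omega,u)\,\nu(\rd u).
\end{equation}
The Poincar\'e inequality \cite[Theorem 18.7]{LP} states that for square integrable $F(\omega)$,
\begin{equation}\label{poinc}
 \Var F=\bE|F-\bE F|^2\le\bE\int|DF|^2\rd\nu .
\end{equation}
It extends to higher moments by a standard argument, which we include.

\begin{lemma}
For bounded $F$ and $r\ge4$,
\begin{equation}\label{poincr}
 \bE|F-\bE F|^r\le C_r\,\bE\Big(\int|DF|^2\rd\nu\Big)^{r/2}+C_r\,\bE\int|DF|^r\rd\nu .
\end{equation}
\end{lemma}

{\it Proof.} Assume $\bE F=0$, put $U=\int|DF|^2\rd\nu$, and write $\|\cdot\|_r$ for the norm
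of $L^r(\bP)$. We have $\big|D|F|^{r/2}\big|^2\le C_r(|F|^{r-2}|DF|^2+|DF|^r)$. Applying
\eqref{poinc} to $|F|^{r/2}$ and using H\"older's inequality, we get
$$
 \|F\|_r^r\le\|F\|_{r/2}^r+C_r\|F\|_r^{r-2}\|U\|_{r/2}+C_r\,\bE\int|DF|^r\rd\nu .
$$
Moreover, $\|F\|_{r/2}\le\|F\|_2^{c}\|F\|_r^{1-c}$ with $c=2/(r-2)$, and
$\|F\|_2^2\le\|U\|_{r/2}$ by \eqref{poinc}. Young's inequality now absorbs the powers of
$\|F\|_r$ into the left side. $\;\Box$

\end{document}
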